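\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Sq}{Sq}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\pic}{\mathrm{pic}}
\newcommand{\bpic}{\mathbf{pic}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_2}
\newcommand{\W}{\mathbb{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
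\newcommand{\Gt}{\widetilde{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\jj}{[\![j]\!]}

\title{The Brauer Group of Topological Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55N34, 55P43, 14F22, 16K50}

\begin{document}

\begin{abstract}
We compute the Brauer group of the ring spectrum $\TMF$ of periodic topological modular forms. It is the sum of a cyclic group of order $48$ and countably many groups of order $2$. An element of order $16$ is found using a delooped $J$-homomorphism, and it is not split by any \'etale cover of $\TMF$. Along the way, we prove that Azumaya algebras over an even periodic ring spectrum with regular $\pi_0$ are \'etale locally trivial, up to a Clifford algebra. It follows that $\Br(KU)=0$ and $\Br(KO)\cong\Z/2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

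Since Baker, Richter and Szymik \cite{BRS} introduced Azumaya algebras over commutative ring spectra, the Brauer group has been one of the basic invariants of such a ring. For connective rings it is well understood. Antieau and Gepner \cite{AG}, extending work of To\"en \cite{Toen}, proved that every Azumaya algebra over a connective $E_\infty$-ring is \'etale locally trivial, which reduces the computation to \'etale cohomology.

Their argument does not apply to periodic rings, and there the computations have been of subgroups. Gepner--Lawson \cite{GL} showed that an Azumaya $KU$-algebra with projective homotopy groups is Morita trivial, and that the kernel of $\Br(KO)\to\Br(KU)$ has order $2$. Antieau--Meier--Stojanoska \cite{AMS} identified $\Br(\TMF)$ with the Brauer group of the derived moduli stack of elliptic curves. They computed the subgroup of classes which are \'etale locally trivial on that stack, up to a finite $2$-group. Two problems remained. The first is whether these subgroups are everything. There is some reason for doubt, since Hopkins--Lurie \cite{HL} found many non-algebraic Azumaya algebras over Morava $E$-theory in the $K(n)$-local category. The second is to determine the finite $2$-group, which depends on differentials in the Picard spectral sequence outside the range of the comparison theorems of Mathew--Stojanoska \cite{MS}.

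In this paper, we solve both problems. Our main result is the following.

\begin{thm}\label{thm:main}
There is an isomorphism
\[
\Br(\TMF)\cong \Z/48\oplus\bigoplus_{\mathbb N}\Z/2 .
\]
This group contains an element of order $16$ which is not split by any faithfully flat \'etale extension of $\TMF$.
\end{thm}

The solution of the first problem has nothing to do with elliptic curves. Call an $E_\infty$-ring $R$ \emph{regular} if it is even and weakly $2$-periodic and $\pi_0R$ is a regular Noetherian domain. The \emph{rank} of a perfect $R$-module $M$ is the generic rank of $\pi_0M\oplus\pi_1M$.

\begin{thm}\label{thm:local}
Let $A$ be an Azumaya algebra over a regular $E_\infty$-ring $R$. The rank of $A$ is either a square or twice a square. In the first case, $A$ is \'etale locally trivial. The second case can only occur if $2$ is invertible in $\pi_0R$.
\end{thm}

The exception is necessary because of the Clifford algebra on one odd generator. Together with \cite{GL}, Theorem~\ref{thm:local} gives:

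\begin{cor}\label{cor:K}
There are isomorphisms $\Br(KU)=0$ and $\Br(KO)\cong\Z/2$.
\end{cor}

For the second problem, we adapt the method by which Beaudry--Bobkova--Hill--Stojanoska \cite{BBHS} computed $\Pic(E_2^{hC_4})$. They bound that group from below by the image of a $J$-homomorphism $RO(C_4)\to\Pic(E_2^{hC_4})$, and from above by the Picard spectral sequence. The two bounds agree, which settles the remaining differentials and all the extensions. We do the same one degree lower. The $J$-homomorphism is a map of spectra, so it can be delooped, and the string orientation lets us apply it to classes which do not come from representations. The identity $\Sq^2e_2=e_1^2e_2+e_1c_2$ in the cohomology of $GL_2(\F_3)$ then yields a Brauer class of order $16$.

As an input, we show that $\Pic(E_2^{hG_{24}})$ is cyclic of order $192$ when the residue field is $\Fb$. In \cite{BBHS}, a differential beyond the comparison range is handled with transfers. We use Rezk's logarithm \cite{Rezk} for this purpose.

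\subsection*{Organization}
Section~\ref{sec:prelim} collects the results we quote. In Section~\ref{sec:local}, which can be read on its own after Section~\ref{sec:az}, we prove Theorem~\ref{thm:local} and Corollary~\ref{cor:K}. In Section~\ref{sec:J}, we define the homomorphism $J$ and obtain the lower bound. The Picard group needed there is computed in Section~\ref{sec:picG}. Section~\ref{sec:final} gives the upper bound and completes the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Azumaya algebras}\label{sec:az}
Let $R$ be an $E_\infty$-ring, and write $R_*=\pi_*R$ and $\otimes=\otimes_R$. An $E_1$-$R$-algebra $A$ is \emph{Azumaya} if it is a compact generator of the category of $R$-modules and the map $A\otimes A^{op}\to\End_R(A)$ is an equivalence. The first condition implies that
\begin{equation}\label{eq:faithful}
A\otimes N\simeq0\quad\Longrightarrow\quad N\simeq0 .
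\end{equation}
The Morita equivalence classes of Azumaya algebras form the group $\Br(R)$. A \emph{splitting} of $A$ is a left $A$-module $P$, perfect over $R$, for which $A\to\End_R(P)$ is an equivalence. The class of $A$ vanishes if and only if $A$ has a splitting.

Let $(X,\mathcal O)$ be a spectral Deligne--Mumford stack whose connected affine \'etale charts are regular, and let $\bpic$ be the \'etale sheaf of spectra associated to the Picard spectrum. Its homotopy sheaves are
\begin{equation}\label{eq:sheaves}
\pi_0\bpic=\Z/2,\qquad \pi_1\bpic=\mathbb G_m,\qquad \pi_t\bpic=\pi_{t-1}\mathcal O\quad(t\geq2),
\end{equation}
and it is the limit of its Postnikov tower \cite{MS,AMS}. If $A$ is \'etale locally trivial, its splittings form a torsor under $\Omega^\infty\bpic$. The class of this torsor in $\pi_{-1}\Gamma(X,\bpic)$ vanishes exactly when $A$ has a global splitting.

Let $\M$ be the moduli stack of elliptic curves over $\Z$, with its sheaf $\mathcal O$ of $E_\infty$-rings, so that $\pi_{2w}\mathcal O=\omega^w$ and $\Gamma(\M,\mathcal O)=\TMF$.

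\begin{thm}[Antieau--Meier--Stojanoska \cite{AMS}]\label{thm:AMS}
The subgroup of $\Br(\TMF)$ consisting of the classes which are \'etale locally trivial on $\M$ is isomorphic to $\pi_{-1}\Gamma(\M,\bpic)$. It is a torsion group whose odd part is $\Z/3$.
\end{thm}

\subsection{The Picard spectral sequence}
The Postnikov tower of $\bpic$ gives a spectral sequence
\[
E_2^{s,t}=H^s(X,\pi_t\bpic)\Longrightarrow\pi_{t-s}\Gamma(X,\bpic).
\]
There is a similar one for $\pic(R)^{hH}$ when a discrete group $H$ acts on $R$. We compare these with the \emph{additive} spectral sequences for $\Gamma(X,\mathcal O)$ and $R^{hH}$, whose differentials we denote by $d_r^+$. A class of stem $n$ and filtration $s$ in the additive spectral sequence lies in $E_2^{s,s+n+1}$, provided that $s+n\geq1$.

\begin{thm}[{Mathew--Stojanoska \cite[5.2.4, 6.1.1]{MS}}]\label{thm:MS}
Let $t\geq2$.
\begin{enumerate}
\item There is a natural equivalence $\tau_{[t,2t-2]}\pic(R)\simeq\Sigma\tau_{[t-1,2t-3]}R$. In particular, $d_r=d_r^+$ on $E_r^{s,t}$ for $r\leq t-1$.
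\item For $x\in E_t^{t,t}$, we have $d_t(x)=d_t^+(x)+x^2$.
\end{enumerate}
\end{thm}

The differentials in (1) are called \emph{stable}. Thus a differential $d_r^+$ leaving stem $n$ and filtration $s$ is stable if $r\leq s+n$.

\subsection{The descent spectral sequence for $\TMF$}
We need a small part of the additive spectral sequence for $\TMF$, which is computed in \cite{Bauer,Konter,CDN}. Classes on the $E_2$-page carry their usual names, and we put
\[
k=\bar\kappa\Delta^{-1}\in H^4(\M,\omega^0),\qquad a=\eta^3c_4c_6\Delta^{-1},\qquad b=\eta^2k .
\]

\begin{prop}\label{prop:DSS}
After localizing at $2$, the following hold.
\begin{enumerate}
\item Each $H^s(\M,\omega^w)$ is a finitely generated $\Z_{(2)}[j]$-module which injects into its $(2,j)$-adic completion.
\item We have $H^2(\M,\omega)=H^4(\M,\omega)=0$ and
\begin{align*}
H^3(\M,\omega)&=\F_2[j]\{a\}, & H^6(\M,\omega^2)&=\F_2[j]\{b\},\\
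H^1(\M,\omega^2)&=\Z/4\{\nu\}, & H^5(\M,\omega^2)&=\Z/4\{\nu k\}.
\end{align*}
The relations $c_4\bar\kappa=\eta^4\Delta$ and $d_3^+(c_6)=c_4\eta^3$ give $d_3^+(a)=jb$ and $a^2=j^2b$.
\item In filtrations $s\geq3$, the groups on the $E_4$-page are finite and killed by $j$. In stems $0$, $-1$ and $-2$, they are generated by the classes of Table~\ref{table} and their multiples by powers of $k^6\Delta$.
\item The class $j$ is a permanent cycle, and $\Delta^m$ is a permanent cycle if and only if $8$ divides $m$. There is a differential $d_9^+(\epsilon k^2)=\eta\kappa k^4$. Finally, $E_{24}=E_\infty$, and this page vanishes in stems $-1$ and $-2$.
\end{enumerate}
\end{prop}

\begin{table}[ht]
\begin{tabular}{|c||c|c||c|c|c||c|c|c|}
\hline
stem & \multicolumn{2}{c||}{$0$} & \multicolumn{3}{c||}{$-1$} & \multicolumn{3}{c|}{$-2$}\\
\hline
class & $\epsilon k^2$ & $k^6\Delta$ & $\nu k$ & $\eta^3k$ & $\eta\kappa k^4$ & $\eta^2k$ & $\nu^2k^2$ & $\kappa k^4$\\
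filtration & $10$ & $24$ & $5$ & $7$ & $19$ & $6$ & $10$ & $18$\\
order & $2$ & $8$ & $4$ & $2$ & $2$ & $2$ & $2$ & $2$\\
\hline
\end{tabular}
\medskip
\caption{The additive $E_4$-page in filtrations $3\leq s\leq 26$.}
\label{table}
\end{table}

\begin{notation}\label{not:E}
Let $C$ be the supersingular curve $y^2+y=x^3$ over $\F_2$. Let $E$ be the Morava $E$-theory of its formal group over $\Fb$, and let $\W=W(\Fb)$. Let
\[
G=\mathrm{Aut}(C_{\Fb})\cong SL_2(\F_3),\qquad \Gt=G\rtimes\Z,
\]
where $\Z$ is generated by the Frobenius automorphism $\phi$ of $\Fb$. The discrete group $\Gt$ acts on $E$ by maps of $\TMF$-algebras.
\end{notation}

The pullback of $\M$ along $\Z[j]\to\W\jj$ is the quotient stack $[\Spec E_0/G]$. The map $\phi-1$ on $\W\jj$ is surjective, with kernel $\Z_2\jj$. So the additive spectral sequences for $E^{hG}$ and $E^{h\Gt}$ are obtained from that of $\TMF$ by flat base change from $\Z[j]$ to $\W\jj$ and $\Z_2\jj$.

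\begin{lem}\label{lem:columns}
Consider the Picard spectral sequence for $\TMF$ localized at $2$, for $E^{hG}$, or for $E^{h\Gt}$. Let $\Lambda$ be $\F_2[j]$, $\Fb\jj$ or $\F_2\jj$ respectively, and let $\wp(g)=g+g^2$.
\begin{enumerate}
\item For $f\in\Lambda$, we have $d_3(fa)=\wp(jf)b$. Hence $E_4^{6,5}\cong\Lambda/\wp(j\Lambda)$.
\item For $s\geq2$, the group $E_{24}^{s,s}$ vanishes unless $s=5$ or $7$.
\item For $s\geq3$, the group $E_{24}^{s,s-1}$ vanishes unless $s=6$, $10$, $18$ or $30$. In the last three cases, it is a subquotient of $\Lambda/j$.
\end{enumerate}
The same holds with $\pic$ replaced by $\tau_{\geq2}\pic$.
\end{lem}

\begin{proof}
Part (1) follows from Theorem~\ref{thm:MS}(2) and Proposition~\ref{prop:DSS}(2). This differential is injective. Every other $d_3$ leaving stem $0$, $-1$ or $-2$ with $t\geq2$ is stable or has zero source. So only the classes of Proposition~\ref{prop:DSS}(3) remain, and each of those in stems $-1$ and $-2$ is the source or the target of an additive differential of length at most $23$.

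The differential $d_9^+(\epsilon k^2)$ is stable. All other classes of positive filtration in stem $0$ have $s\geq24$, so their differentials are stable too. In stem $-1$, the class $\eta\kappa k^4$ is a boundary, and the other classes above filtration $7$ have $s\geq29$, so their differentials are stable. This proves (2).

A class of filtration $s>30$ in stem $-2$ either supports a differential, which is stable, or is hit from a filtration greater than $7$, again by a stable differential. This proves (3).
\end{proof}

In particular, these spectral sequences converge strongly in degrees $0$ and $-1$.

\section{Azumaya Algebras over Regular Ring Spectra}\label{sec:local}

The goal of this section is to prove Theorem~\ref{thm:local}. Until Section~\ref{sec:etale}, we assume that $R$ is regular and that $R_0$ is a complete local ring with separably closed residue field $\Bbbk$. Let $x_1,\dots,x_d$ be a regular system of parameters, and fix an Azumaya $R$-algebra $A$.

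An $R$-module is perfect if and only if its homotopy is finitely generated over $R_*$. Nakayama's lemma gives the following, by induction on the number of parameters.

\begin{lem}\label{lem:nak}
Let $N$ be a perfect $R$-module, let $\underline x$ be a subsequence of the $x_i$, and let $N/\underline x$ be the iterated cofiber. If $N/\underline x\simeq0$, then $N\simeq0$. If $\pi_*(N/\underline x)$ is even, then $\pi_*N$ is even, $\underline x$ is a regular sequence on it, and $\pi_*(N/\underline x)=(\pi_*N)/\underline x$.
\end{lem}

\subsection{The closed point}
Choose an $E_1$-$R$-algebra structure on each $R/x_i$, as we may by \cite{Angeltveit}. Put
\[
K(i)=R/x_1\otimes\dots\otimes R/x_i,\qquad K=K(d),\qquad H(X)=\pi_*(K\otimes X).
\]
The ring $K_*=\Bbbk[u^{\pm1}]$ is a graded field, and the multiplication $\mu$ of $K$ induces K\"unneth isomorphisms $H(X)\otimes_{K_*}H(X')\cong H(X\otimes X')$. We do not assume that $\mu$ is homotopy commutative.

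The Bockstein $R/x_i\to\Sigma R\to\Sigma R/x_i$ is a derivation \cite{Strickland}. These maps give anticommuting square-zero derivations $Q_i$ of $K$, and so of the graded algebra $H(A)$. By the K\"unneth isomorphism, the products $Q_S$, for $S\subseteq\{1,\dots,d\}$, form a $K_*$-basis of $\pi_*\End_R(K)$. For the same reason, the maps $\mu\circ(Q_S\otimes Q_{S'})$ form a basis of $\pi_*\Hom_R(K\otimes K,K)$. The idea of studying $A$ through $H(A)$ and these operations is taken from \cite{HL}.

\begin{lem}\label{lem:generate}
The algebra $\End_{K_*}(H(A))$ is generated by the left multiplications, the right multiplications (with Koszul signs), and the $Q_i$.
\end{lem}

\begin{proof}
Since $A$ is Azumaya, the action map
\[
H(A)\otimes_{K_*}H(A^{op})\cong H(\End_R(A))\longrightarrow\End_{K_*}(H(A))
\]
is an isomorphism. The first factor acts by left multiplication. Expanding the opposite of $\mu$ in the basis above, we see that $y\in H(A^{op})$ acts by a $K_*$-linear combination of the operators $z\mapsto\pm Q_S(z)Q_{S'}(y)$.
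\end{proof}

\begin{lem}\label{lem:unit}
No homogeneous unit of $H(A)$ lies in the image of $Q_i$.
\end{lem}

\begin{proof}
If $v=Q_iz$ is a unit, then $Q_i(v^{-1})=0$, so $1=\pm Q_i(v^{-1}z)$. Let $B$ be the tensor product of $A$ and the $R/x_l$ for $l\neq i$. Then $H(A)=\pi_*(B/x_i)$, and the image of $Q_i$ is the reduction of the $x_i$-torsion of $\pi_*B$. So there is an element $y\in\pi_0B$ with $x_iy=0$ and $y\equiv1$ modulo $x_i$. As $\pi_0B$ is a finite $R_0$-algebra, $y$ is a unit. Hence $B[x_i^{-1}]\simeq0$, which contradicts \eqref{eq:faithful}.
\end{proof}

The next argument is of the kind used in the theory of differentiably simple rings \cite{Block}.

\begin{prop}\label{prop:simple}
Either $H(A)\cong\End_{K_*}(V)$ for a graded $K_*$-vector space $V$, or the characteristic of $\Bbbk$ is not $2$ and $\dim_{K_*}H(A)$ is twice a square.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:generate}, a proper graded two-sided ideal which is stable under all the $Q_i$ is zero. Let $I$ be a maximal graded two-sided ideal. By the Leibniz rule,
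\[
\{z : Q_Sz\in I\text{ for all }S\}
\]
is a proper stable ideal containing $I^{d+1}$. So $I$ is nilpotent. If $I\neq0$, then $Q_iI\not\subseteq I$ for some $i$. The subspace $I+Q_iI$ is an ideal, so it contains $1$. Then $Q_iI$ contains a unit, contrary to Lemma~\ref{lem:unit}. Hence $H(A)$ is graded simple.

Let $z$ be a homogeneous element of the graded center. Then $Q_iz$ is graded central, so it is zero or a unit, and by Lemma~\ref{lem:unit} it is zero. By Lemma~\ref{lem:generate}, multiplication by $z$ is graded central in $\End_{K_*}(H(A))$. So $z\in K_*$.

By the graded Wedderburn theorem, $H(A)$ is a matrix algebra over a graded division algebra $D$ with graded center $K_*$. Since $\Bbbk$ is separably closed, $D_0$ is a purely inseparable field extension of $\Bbbk$. It has no nontrivial $\Bbbk$-automorphisms, so it is central in $D$, and $D_0=\Bbbk$. Thus $D=K_*$, or $D=K_*\oplus K_*e$ with $e$ of degree $1$. In characteristic $2$ the element $e$ would be graded central, which is impossible.
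\end{proof}

\subsection{Lifting the simple module}
We now prove the following statement.

\begin{prop}\label{prop:complete}
If $H(A)\cong\End_{K_*}(V)$, then $A$ has a splitting.
\end{prop}

Let $B_i=K(i)\otimes A$, so that $B_0=A$. Let $\D_i$ be the $\infty$-category of left $B_i$-modules which are perfect over $R$. Every $N\in\D_i$ is a compact $B_i$-module. Indeed, $N$ is compact over $K(i)$ because $\pi_*K(i)$ is regular, so $A\otimes N$ is compact over $B_i$. As $A$ is a compact $A$-bimodule, $N$ lies in the thick subcategory generated by $A\otimes N$. In particular, mapping spectra in $\D_i$ are perfect $R$-modules.

A primitive idempotent of $H(A)$ gives a module $P_d\in\D_d$ with $\pi_*P_d=V$. It has $\pi_*\End_{B_d}(P_d)=K_*$, and every $B_d$-module is a sum of copies of $P_d$ and $\Sigma P_d$. A \emph{lift} of $P_d$ to $\D_i$ is an object $P$ with $B_d\otimes_{B_i}P\simeq P_d$.

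\begin{lem}\label{lem:lift}
Any two lifts of $P_d$ to $\D_i$ are equivalent. A lift $P$ is a compact generator of the category of $B_i$-modules, and
\[
\pi_*\End_{B_i}(P)=R_*/(x_1,\dots,x_i).
\]
\end{lem}

\begin{proof}
For $N\in\D_i$, adjunction gives
\begin{equation}\label{eq:reduce}
\Hom_{B_i}(P,N)/(x_{i+1},\dots,x_d)\simeq\Hom_{B_d}(P_d,B_d\otimes_{B_i}N).
\end{equation}
If $N$ is another lift, Lemma~\ref{lem:nak} shows that the identity of $P_d$ lifts to a map $P\to N$, and that this map is an equivalence.

For $N=P$, the same lemma shows that $\pi_*\End_{B_i}(P)=R_*/I$, where $R_0/I$ is a regular local ring with parameters $x_{i+1},\dots,x_d$. For $l\leq i$ we have $P[x_l^{-1}]\simeq0$, so $x_l$ is nilpotent in $R_0/I$, and hence zero. Comparing dimensions gives $I=(x_1,\dots,x_i)$.

It follows that $\Hom_{B_i}(P,B_i)$ is perfect over $\End_{B_i}(P)$. So the cofiber $N$ of the evaluation map from $P\otimes_{\End(P)}\Hom_{B_i}(P,B_i)$ to $B_i$ lies in $\D_i$, and $\Hom_{B_i}(P,N)\simeq0$. By \eqref{eq:reduce} and Lemma~\ref{lem:nak}, $N\simeq0$. Hence $P$ generates.
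\end{proof}

\begin{lem}\label{lem:step}
Let $i\geq1$. If $P_d$ lifts to $\D_i$, then it lifts to $\D_{i-1}$.
\end{lem}

\begin{proof}
Let $P\in\D_i$ be a lift. Write $x=x_i$ and $\fp=(x_1,\dots,x_i)$. Let $f^*=R/x\otimes-$ and $f_*$ be extension and restriction of scalars along $B_{i-1}\to B_i$.

\emph{The first stage.} Let $X_1=f_*P$, and let $F$ be the fiber of the counit $q_1\colon f^*X_1\to P$. As an $R$-module, $F$ is $\Sigma P$. Counting dimensions, $B_d\otimes_{B_i}F$ is $P_d$ or $\Sigma P_d$, so $F$ is $P$ or $\Sigma P$ by Lemma~\ref{lem:lift}. In the first case,
\[
\End_{B_{i-1}}(X_1)/x\simeq\End_{B_i}(f^*X_1)
\]
would have even homotopy. Then $x$ would act injectively on $\pi_*\End_{B_{i-1}}(X_1)$ by Lemma~\ref{lem:nak}, whereas it acts nilpotently. So $F\simeq\Sigma P$.

\emph{The tower.} Suppose that we have $X_n\in\D_{i-1}$ with $X_n[x^{-1}]\simeq0$, and a map $X_n\to X_1$ whose adjoint $q_n$ fits in a cofiber sequence
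\[
f^*X_n\xrightarrow{\ q_n\ }P\xrightarrow{\ w_n\ }\Sigma^2P .
\]
If $w_n=0$, choose $r_n$ so that $(q_n,r_n)\colon f^*X_n\to P\oplus\Sigma P$ is an equivalence. Let $X_{n+1}$ be the fiber of the map $X_n\to\Sigma X_1$ adjoint to $r_n$. The map $r_n$ is the composite $f^*X_n\to\Sigma f^*X_1\to\Sigma P$, so there is a fiber sequence
\[
f^*X_{n+1}\longrightarrow\fib(r_n)\longrightarrow\fib(\Sigma q_1)\simeq\Sigma^2P .
\]
Since $q_n$ identifies $\fib(r_n)$ with $P$, this is a sequence of the required form for $X_{n+1}$. Moreover, the map $\fib(q_{n+1})\to\fib(q_n)$ is null.

\emph{The obstructions vanish.} Suppose that $w_n$ is the first nonzero obstruction, and localize everything at $\fp$. By Lemma~\ref{lem:lift}, $\pi_*\End_{B_i}(P)$ is a graded domain which becomes an even graded field. So $w_n$ becomes invertible, and $f^*X_n\simeq0$. Also, every $B_i$-module is now a sum of copies of the inequivalent simple objects $P$ and $\Sigma P$.

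Consider the localized $B_{i-1}$-modules $M$ with finitely generated homotopy and $M[x^{-1}]\not\simeq0$. By \eqref{eq:faithful}, $B_{i-1}$ is one of these. Choose $M$ so that $f^*M$ has as few summands as possible. By Nakayama's lemma $f^*M\not\simeq0$, so after suspending $M$ there is a nonzero map $f^*M\to P$. Let $g_1\colon M\to X_1$ be its adjoint.

Suppose that $g_1$ lifts to $g_m\colon M\to X_m$ for some $m<n$. The first component of
\[
f^*g_m\colon f^*M\longrightarrow P\oplus\Sigma P
\]
is nonzero. If the second were also nonzero, then $f^*g_m$ would be split surjective. The fiber $M'$ of $g_m$ has $M'[x^{-1}]\simeq M[x^{-1}]$, and $f^*M'$ would have fewer summands than $f^*M$. So the second component is zero, which says that $g_m$ lifts to $X_{m+1}$. By induction $g_1$ lifts to $X_n$. Its adjoint then factors through $f^*X_n\simeq0$, a contradiction.

\emph{The limit.} The tower therefore continues indefinitely. Let $P'=\lim X_n$. Since $R/x$ is a perfect $R$-module, $f^*P'\simeq\lim f^*X_n\simeq P$. The module $P'$ is $x$-complete and $P'/x$ has finitely generated homotopy. As $R_0$ is complete, $P'$ has finitely generated homotopy. So $P'$ is a lift of $P_d$ to $\D_{i-1}$.
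\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:complete}]
By Lemma~\ref{lem:step}, there is an $A$-module $P$, perfect over $R$, with $H(P)\cong V$. The map $A\to\End_R(P)$ induces the isomorphism $H(A)\to\End_{K_*}(V)$. By Lemma~\ref{lem:nak}, it is an equivalence.
\end{proof}

\begin{rem}
We used \eqref{eq:faithful} twice, each time for a module on which some $x_i$ is invertible. A $K(n)$-local Azumaya algebra need not satisfy this condition, so there is no conflict with \cite{HL}.
\end{rem}

\subsection{\'Etale local triviality}\label{sec:etale}
We now let $R$ be any regular $E_\infty$-ring.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $R'$ be the completion of the strict henselization of $R$ at a point of $\Spec R_0$, and let $A'=R'\otimes A$. It has the same rank as $A$. In the first case of Proposition~\ref{prop:simple}, $A'$ has a splitting, so its rank is a square.

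In the second case, $2$ is invertible in $R'$. There is then an Azumaya $R'$-algebra $Cl$ with $\pi_*Cl=R'_*\langle e\rangle/(e^2-u)$, where $e$ has degree $1$ and $u$ is a unit \cite{BRS,GL}. The dimension of $H(A'\otimes Cl)$ is a square, so $A'\otimes Cl$ has a splitting. Hence the rank of $A$ is twice a square.

No positive integer is both a square and twice a square, so the same case occurs at every point. This proves the first and last assertions.

Now suppose that the rank is a square. A splitting is a compact module, so a splitting over a strict henselization spreads to an \'etale neighborhood. We may therefore assume that $R_0$ is strictly henselian, with maximal ideal $\fm$, and we construct a splitting by induction on $d=\dim R_0$. Let $\widehat R$ be the completion. We know that $\widehat A=\widehat R\otimes A$ has a splitting $\widehat P$. If $d=0$, there is nothing more to prove.

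If $d=1$, then $\widehat P$ is a sum of shifts of cyclic modules, and it has a free summand because its rank is positive. After a shift, $\widehat P\simeq\widehat A\hat e$ for an idempotent $\hat e\in\pi_0\widehat A$. Since $\pi_0A$ is finite over a henselian ring, it contains an idempotent $e$ congruent to $\hat e$ modulo $\fm$. These two idempotents are conjugate in $\pi_0\widehat A$. By faithful flatness, $Ae$ is a splitting of $A$.

If $d\geq2$, let $U$ and $\widehat U$ be the punctured spectra of $R$ and $\widehat R$. By induction, $A$ is \'etale locally trivial on $U$. We claim that the cofiber of
\[
\Gamma(U,\bpic)\longrightarrow\Gamma(\widehat U,\bpic)
\]
has trivial $\pi_0$. The higher cohomology of the structure sheaf is local cohomology, so it is the same for $U$ and $\widehat U$. By \eqref{eq:sheaves}, the cofiber for $\tau_{\geq2}\bpic$ is therefore $2$-connective. On both schemes, $H^1(\mathbb G_m)=0$ by factoriality, $H^1(\Z/2)=0$ by Zariski--Nagata purity, and $H^2(\mathbb G_m)=0$ by purity for the Brauer group \cite{Ces}. So the map for $\tau_{\leq1}\bpic$ is the identity of $\Z/2$ on $\pi_0$, and its source has trivial $\pi_{-1}$. This proves the claim.

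The map is thus injective on $\pi_{-1}$, so $A|_U$ has a splitting. It is surjective on $\pi_0$, so we can twist this splitting by an invertible module to make it agree with $\widehat P$ on $\widehat U$. Base change to $\widehat R$ is an equivalence on $\fm$-power torsion modules, so formal gluing gives a symmetric monoidal equivalence
\[
\mathrm{Mod}(R)\simeq\mathrm{Mod}(\widehat R)\times_{\mathrm{QCoh}(\widehat U)}\mathrm{QCoh}(U).
\]
The two splittings glue to a splitting of $A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:K}]
By Theorem~\ref{thm:local}, $\Br(KU)$ injects into $\pi_{-1}\Gamma(\Spec KU,\bpic)$. This group vanishes by \eqref{eq:sheaves}, since $H^1(\Spec\Z,\Z/2)$ and $H^2(\Spec\Z,\mathbb G_m)$ are zero and quasi-coherent sheaves on $\Spec\Z$ have no higher cohomology. So $\Br(KO)$ is the kernel of $\Br(KO)\to\Br(KU)$, which is $\Z/2$ by \cite{GL}.
\end{proof}

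\begin{cor}\label{cor:TMF}
There is an isomorphism $\Br(\TMF)\cong\pi_{-1}\Gamma(\M,\bpic)$.
\end{cor}

\begin{proof}
The stack $\M$ is irreducible, so an Azumaya algebra has the same rank on all connected affine charts. Some chart has a point of characteristic $2$, so this rank is a square. Now apply Theorems~\ref{thm:local} and~\ref{thm:AMS}.
\end{proof}

\section{The Homomorphism $J$ and a Class of Order $16$}\label{sec:J}

The stable $J$-homomorphism gives a map of spectra $\tau_{\geq2}ko\to\pic(\TMF)$. The $E_\infty$ string orientation of Ando--Hopkins--Rezk \cite{AHR} is a nullhomotopy of its restriction to $\tau_{\geq8}ko$. As in \cite{ABG}, we obtain a map
\[
Y:=\tau_{[2,4]}ko\longrightarrow\pic(\TMF).
\]
Here $\pi_2Y=\Z/2$ and $\pi_4Y=\Z$, and the $k$-invariant is $\beta\Sq^2$, where $\beta$ is the integral Bockstein. A generator of $\pi_4Y$ maps to $\nu\in\pi_3\TMF$.

\begin{defn}
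Let a discrete group $H$ act on a commutative $\TMF$-algebra $R$. The map $Y\to\pic(R)$ is equivariant for the trivial action on $Y$. We let
\[
J_R^H\colon Y^n(BH)\longrightarrow\pi_{-n}\pic(R)^{hH}
\]
be the induced homomorphism. We use the same name for its composite with $H^{n+4}(H,\Z)\to Y^n(BH)$.
\end{defn}

An oriented virtual representation $V$ of dimension $0$ defines a class in $Y^0(BH)$, whose image is $R\wedge S^V$. So for $n=0$ this is the homomorphism of \cite{BBHS}. We need the case $n=1$, for $R=E$ and $H=\Gt$ as in Notation~\ref{not:E}. In the rest of this section, cohomology groups of $G$ and $\Gt$ are localized at $2$.

\begin{lem}\label{lem:two}
Let $z\in Y^1(X)$ have image $w\in H^3(X,\Z/2)$. Then $2z$ is the image of a class $y\in H^5(X,\Z)$ whose reduction modulo $2$ is $\Sq^2w$.
\end{lem}

\begin{proof}
Multiplication by $2$ on $Y$ lifts to a map $p\colon Y\to\Sigma^4H\Z$, which has degree $2$ on $\pi_4$. Its reduction modulo $2$ vanishes on $\Sigma^4H\Z$. So this reduction factors through a map $\Sigma^2H\Z/2\to\Sigma^4H\Z/2$, which is $0$ or $\Sq^2$. If it were $0$, then $p$ would be divisible by $2$, and $p/2$ would split $Y$. The $k$-invariant is nonzero, so the map is $\Sq^2$.
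\end{proof}

In positive degrees, $H^*(G,\Z)$ is $\Z/8$ in the multiples of $4$ and is zero otherwise. The Wang sequence gives
\[
H^5(\Gt,\Z)\cong H^4(G,\Z)_\phi,\qquad H^6(\Gt,\Z)=0,
\]
where the subscript denotes coinvariants.

\begin{lem}\label{lem:z}
There is a class $z\in Y^1(B\Gt)$ such that $2z$ is the image of a generator of $H^5(\Gt,\Z)$.
\end{lem}

\begin{proof}
The action on $C[3](\Fb)$ gives a homomorphism $\Gt\to GL_2(\F_3)$. It maps $G$ isomorphically onto $SL_2(\F_3)$, and $\det\phi=-1$ by the Weil pairing.

By Quillen \cite{Quillen}, $H^*(GL_2(\F_3),\F_2)$ injects into the cohomology $\F_2[s,t]$ of the diagonal subgroup, and it contains the classes
\[
e_1=s+t,\qquad e_2=s^2t+st^2,\qquad c_2=s^2t^2 .
\]
We compute
\[
\Sq^2e_2=s^4t+st^4=e_1^2e_2+e_1c_2 .
\]
The class $e_1$ is the determinant. On $\Gt$ it is the pullback $\chi$ of the generator of $H^1(\Z,\F_2)$, so its square is zero. The class $c_2$ is nonzero on the center, and hence on $G$. So $\Sq^2e_2=\chi c_2$ in $H^5(\Gt,\F_2)$, and this class is nonzero by the Wang sequence.

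Since $H^6(\Gt,\Z)=0$, the class $e_2$ lifts to some $z\in Y^1(B\Gt)$. The class $y$ of Lemma~\ref{lem:two} is nonzero modulo $2$, so it generates the cyclic group $H^5(\Gt,\Z)$.
\end{proof}

To find the order of $J_E^{\Gt}(z)$, we use the following result. Its proof is postponed to Section~\ref{sec:picG}.

\begin{prop}\label{prop:picG}
The group $\Pic(E^{hG})=\pi_0\pic(E)^{hG}$ is cyclic of order $192$, generated by $\Sigma E^{hG}$. The homomorphism $J_E^G$ is injective on $H^4(G,\Z)_{(2)}\cong\Z/8$.
\end{prop}

\begin{prop}\label{prop:lower}
The group $\pi_{-1}(\tau_{\geq2}\pic(E))^{h\Gt}$ contains an element of order $16$.
\end{prop}

\begin{proof}
The Wang sequence for $\pic(E)^{h\Gt}=(\pic(E)^{hG})^{h\Z}$ gives an injection
\[
\Pic(E^{hG})_\phi\longrightarrow\pi_{-1}\pic(E)^{h\Gt}.
\]
By Proposition~\ref{prop:picG}, $\phi$ acts trivially on $\Pic(E^{hG})$, and so also on $H^4(G,\Z)$. By naturality of the Wang sequence, $J_E^{\Gt}$ is injective on $H^5(\Gt,\Z)\cong\Z/8$. Hence $z$ and $J_E^{\Gt}(z)$ both have order $16$. Since $Y$ is $2$-connective, $J_E^{\Gt}$ factors through the group in the statement.
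\end{proof}

\section{The Picard Group at the Supersingular Point}\label{sec:picG}

In this section, we prove Proposition~\ref{prop:picG}. The identification of $\Pic(E^{hG})$ with $\pi_0\pic(E)^{hG}$ is Galois descent \cite{MS}. We begin with the algebraic Picard group.

\begin{lem}\label{lem:alg}
The group $H^1(G,E_0^\times)$ is cyclic of order $12$, generated by $\omega$.
\end{lem}

\begin{proof}
The center $\{\pm1\}$ acts trivially on $E_0$. The quotient $\overline G$ acts faithfully, with invariants $\W\jj$. By inflation and restriction, $H^1(\overline G,E_0^\times)$ has index at most $2$ in $H^1(G,E_0^\times)$.

Both $E_0$ and $\W\jj$ are factorial. By Hilbert's Theorem 90, $H^1(\overline G,E_0^\times)$ is the group of invariant divisors on $E_0$ modulo the divisors on $\W\jj$. Its order is the product of the ramification indices over the height one primes of $\W\jj$. The inertia groups are trivial except at $j=0$ and $j=1728$, where they have orders $3$ and $2$. So $H^1(G,E_0^\times)$ has order at most $12$.

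The curves at these two primes have cyclic automorphism groups of orders $6$ and $4$, which act faithfully on the fibers of $\omega$. So $\omega$ has order $12$.
\end{proof}

By Lemma~\ref{lem:columns}, the other contributions to $\Pic(E^{hG})$ lie in filtrations $5$ and $7$. These groups are infinite on the $E_4$-page, and Theorem~\ref{thm:MS} does not give enough differentials to make them finite. We use the logarithm instead.

\begin{lem}\label{lem:log}
There is a $G$-equivariant map of spectra $\ell\colon\mathrm{gl}_1(E)\to E$ whose effect on $\pi_{2w}$, for $w\geq2$, has the form $1-T+2T'$. Here $T$ and $T'$ are additive and $G$-equivariant, and $T$ is semilinear for the Frobenius of $\W$.
\end{lem}

\begin{proof}
Let $\ell$ be the $K(2)$-local logarithm. At height $2$ and the prime $2$, Rezk's formula \cite[Theorem 1.11]{Rezk} reads
\[
\ell(x)=\frac12\log\frac{x^2\,\psi_D(x)}{\prod_L\psi_L(x)} .
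\]
Here $L$ runs over the three subgroups of order $2$ in $D=(\Z/2)^2$. The $\psi$ are the power operations attached to the corresponding subgroups of the formal group. They are ring homomorphisms, and each $\psi_L$ restricts to the Frobenius on $\W$.

For $y\in\widetilde E^0(S^{2w})$, all products vanish, so
\[
\ell(1+y)=y-\tfrac12\sum_L\psi_L(y)+\tfrac12\psi_D(y).
\]
The operation $\psi_D$ comes from the isogeny $[2]$, so it is divisible by $2^w$ on this group. Take $T=\frac12\sum_L\psi_L$ and $T'=\frac14\psi_D$.
\end{proof}

\begin{lem}\label{lem:cycles}
In the Picard spectral sequence for $E^{hG}$, there are at most four permanent cycles in $E_2^{5,5}$ and at most two in $E_4^{7,7}$.
\end{lem}

\begin{proof}
These groups are $\W/4\{\nu k\}$ and $\Fb\{\eta^3k\}$. They agree with the corresponding additive groups, since the $d_3$-differentials entering and leaving $E_3^{7,7}$ are stable.

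By Proposition~\ref{prop:DSS}, no further additive differential hits either group, and the $E_\infty$-page vanishes in stem $-1$. So neither group contains a nonzero additive permanent cycle. The map $\Sigma\ell\colon\tau_{\geq2}\pic(E)\to\Sigma E$ induces a map of spectral sequences. Hence it sends the permanent cycles of the Picard spectral sequence in these two groups to zero.

By Lemma~\ref{lem:log}, $\ell$ acts on each of the one-dimensional $\Fb$-vector spaces
\[
\W/2\{\nu k\},\qquad 2\W/4\{\nu k\},\qquad\Fb\{\eta^3k\}
\]
by a map of the form $\alpha\mapsto\alpha+c\alpha^2$. The kernel of such a map has at most two elements.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:picG}]
Lemmas~\ref{lem:columns}, \ref{lem:alg} and~\ref{lem:cycles} bound the order of $\Pic(E^{hG})$ by $2\cdot12\cdot4\cdot2=192$. Suppose that $\Sigma^nE^{hG}$ is trivial. By Lemma~\ref{lem:alg}, $n=24m$ for some $m$. Some unit multiple of $\Delta^m$ is then a permanent cycle, so $8$ divides $m$ by Proposition~\ref{prop:DSS}(4). This proves the first assertion.

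All of the bounds are therefore attained. So the subgroup $N$ of elements of filtration at least $5$ is cyclic of order $8$. Its quotient $E_\infty^{5,5}$ is a subgroup of $H^5(G,\pi_4E)$ of order $4$.

The map $\Sigma^4H\Z\to\pic(E)$ lifts to $\tau_{\geq4}\pic(E)=\tau_{\geq5}\pic(E)$. Its projection to $\Sigma^5H\pi_4E$ is a class in $H^1(G,\pi_4E)$, and restriction to $S^4$ shows that this class is $\nu$. So for $x\in H^4(G,\Z)$, the element $J_E^G(x)$ lies in $N$ and has leading term $\nu x$.

The group $G$ has periodic cohomology of period $4$. If $x$ generates $H^4(G,\Z)_{(2)}$, then $\nu x$ therefore has the same order as $\nu$, which is $4$. Thus $J_E^G(x)$ generates $E_\infty^{5,5}$, and so it generates $N$.
\end{proof}

\section{The Picard Spectral Sequence for $\TMF$}\label{sec:final}

We now prove the upper bound, and pass from the supersingular point to $\M$. First we remove the bottom two rows of the spectral sequence.

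\begin{lem}\label{lem:rows}
The map $\pi_{-1}\Gamma(\M,\tau_{\geq2}\bpic)\to\pi_{-1}\Gamma(\M,\bpic)$ is an isomorphism.
\end{lem}

\begin{proof}
We have $H^1(\M,\Z/2)=0$ and $H^2(\M,\mathbb G_m)=0$ \cite{AM,AMS}. So $\pi_{-1}\Gamma(\M,\tau_{\leq1}\bpic)=0$, and the map is surjective. Since $\Pic(\M)$ is generated by $\omega$ \cite{FO}, the group $\pi_0\Gamma(\M,\tau_{\leq1}\bpic)$ is generated by the image of $\Sigma\TMF$. So the map is injective.
\end{proof}

Let
\[
\mathcal P=\lim_n\Gamma(\M,\tau_{[2,n]}\bpic)_{(2)},\qquad
\widehat{\mathcal P}=(\tau_{\geq2}\pic(E))^{h\Gt}.
\]
The groups $H^s(\M,\omega^w)$ with $s>0$ are killed by $24$, so in degrees at most $1$ the tower for $\tau_{\geq2}\bpic$ splits into $2$-primary and $3$-primary parts. By Corollary~\ref{cor:TMF} and Lemma~\ref{lem:rows},
\[
\Br(\TMF)_{(2)}\cong\pi_{-1}\mathcal P .
\]

\begin{prop}\label{prop:upper}
The group $\pi_{-1}\mathcal P$ is killed by $16$. The group $\pi_{-1}\widehat{\mathcal P}$ is cyclic of order $16$, and its generators are detected by $b=\eta^2k$.
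\end{prop}

\begin{proof}
By Lemma~\ref{lem:columns}, each of these groups has at most four nonzero filtration quotients, all killed by $2$. The map $\wp$ is bijective on $j\F_2\jj$. So for $\widehat{\mathcal P}$ we have $E_4^{6,5}=\F_2\{b\}$, and all four quotients have order at most $2$. By Proposition~\ref{prop:lower}, this upper bound is attained by a cyclic group.
\end{proof}

\begin{prop}\label{prop:global}
There is an exact sequence
\[
0\longrightarrow j\F_2[j]/\wp(j\F_2[j])\longrightarrow\pi_{-1}\mathcal P\longrightarrow\pi_{-1}\widehat{\mathcal P}\longrightarrow0 .
\]
\end{prop}

\begin{proof}
Let $Z$ be the cofiber of $\mathcal P\to\widehat{\mathcal P}$, filtered by the cofibers of the two towers. By Proposition~\ref{prop:DSS}(1), the map of $E_2$-pages is injective. So the $E_2$-page for $Z$ is its cokernel, with the induced $d_3$.

By Proposition~\ref{prop:DSS}(3), the map of additive $E_4$-pages is an isomorphism for $s\geq3$. So $d_3^+$ is exact on the cokernel in these filtrations. For $t\geq6$, the $d_3$-differentials entering and leaving $E_3^{s,t}$ are stable. The groups $E_2^{4,3}$ and $E_2^{5,5}$ for $Z$ vanish by Proposition~\ref{prop:DSS}(2). Thus, in degrees $0$ and $-1$, the $E_4$-page for $Z$ consists only of the kernel and cokernel of $d_3\colon E_3^{3,3}\to E_3^{6,5}$. By Lemma~\ref{lem:columns}(1), this map is
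\[
\wp\colon j\F_2\jj/j\F_2[j]\longrightarrow\F_2\jj/\F_2[j].
\]
Since $\wp$ is bijective on $j\F_2\jj$, this map is surjective, and its kernel is isomorphic to $j\F_2[j]/\wp(j\F_2[j])$. Hence $\pi_{-1}Z=0$, and $\pi_0Z$ is this kernel, concentrated in filtration $3$.

By Lemma~\ref{lem:columns}(2), every element of $\pi_0\widehat{\mathcal P}$ has filtration at least $5$, so it maps to zero in $\pi_0Z$. The result now follows from the long exact sequence of homotopy groups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $j\F_2[j]/\wp(j\F_2[j])$ has as a basis the odd powers of $j$. By Proposition~\ref{prop:upper}, the sequence of Proposition~\ref{prop:global} is a sequence of $\Z/16$-modules whose last term is free, so it splits. Adding the odd part given by Theorem~\ref{thm:AMS}, we get
\[
\Br(\TMF)\cong\Z/3\oplus\Z/16\oplus\bigoplus_{\mathbb N}\Z/2 .
\]

Let $\zeta$ be a generator of the summand $\Z/16$. Its image in $\pi_{-1}\pic(E)^{hG}$ has leading term $b$, which is nonzero in $E_4^{6,5}=\Fb\jj/\wp(j\Fb\jj)$. The only later differentials which could hit this class come from $E^{0,0}$ and $E^{1,1}$. These groups consist of permanent cycles by Lemma~\ref{lem: alg} and the existence of the module $\Sigma E^{hG}$. So $\zeta$ is nonzero in $\Br(E^{hG})$.

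The ring $\pi_0E^{hG}$ is a nilpotent extension of $\W\jj$, so it is strictly henselian. The map $\TMF\to E^{hG}$ therefore factors through every faithfully flat \'etale extension of $\TMF$, and no such extension splits $\zeta$.
\end{proof}

\end{document}
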